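\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\F{{\mathbb F}}
\newcommand\dist{\operatorname{dist}}
\newcommand\diam{\operatorname{diam}}
\newcommand\osc{\operatorname{osc}}
\newcommand\QS{\operatorname{QS}}
\newcommand\eps{\epsilon}
\newcommand\ga{\gamma}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Quasisymmetric rigidity of Menger sponges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $N\ge 6$ the only quasisymmetric self-homeomorphisms of the standard Menger sponge $M_N\subseteq\R^3$ are its $48$ isometries. More generally, every quasisymmetry between connected open subsets of two such sponges is the restriction of a Euclidean similarity. The proof replaces planar uniformization by a homological length--area inequality and a study of quasisymmetric reflections. For $N=3,4,5$ it reduces rigidity to a uniform distortion bound, which we leave open.
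\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Fix an integer $N\ge3$. Cut the unit cube $[0,1]^3$ into $N^3$ equal closed cubes, and keep the $12N-16$ cubes that meet one of its edges. Do the same in each cube that was kept, and continue. The resulting compact set, with the Euclidean metric, is the \emph{standard Menger sponge} $M_N$. The classical sponge is $M_3$, and all the sets $M_N$ are homeomorphic to it.

An embedding $f$ of one metric space into another is $\eta$-\emph{quasisymmetric}, where $\eta$ is a homeomorphism of $[0,\infty)$, if
$$
d(x,y)\le t\,d(x,z)\quad\text{implies}\quad d(f(x),f(y))\le\eta(t)\,d(f(x),f(z)).
$$
A \emph{quasisymmetry} is a homeomorphism that is $\eta$-quasisymmetric for some $\eta$. The quasisymmetries of a space $X$ onto itself form a group $\QS(X)$. We call this group \emph{uniform} if a single $\eta$ works for all its elements.

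Much of the interest in these maps comes from hyperbolic groups, whose quasi-isometries correspond to quasisymmetries of the boundary (see \cite{Bo1}). The Sierpi\'nski carpet and the Menger curve are the basic one-dimensional boundaries without local cut points, and their self-similar models are natural test cases.

For carpets, Bonk and Merenkov \cite{BM1,BM2} proved that the standard square carpets have no quasisymmetries other than isometries, and that no two of them are quasisymmetrically equivalent. Other self-similar carpets are studied in \cite{ZS,WW}, and carpet Julia sets in \cite{BLM}. The theory is planar. Its starting point is that homeomorphisms of a carpet permute the peripheral circles, which makes carpet modulus, uniformization \cite{Bo2} and Schottky maps \cite{BKM,Me} available.

The Menger curve has no such structure. It is topologically homogeneous \cite{An}, so a homeomorphism of $M_N$ need not respect faces, edges or corners. Rigidity is known for the Menger curves that bound Fuchsian buildings, by work of Bourdon--Pajot \cite{BP1} and Xie \cite{Xi} that uses Loewner metrics on these boundaries. To our knowledge, the group $\QS(M_N)$ was not known to be finite for any $N$. We determine it for all but three values.

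\begin{theorem}\label{thm:global}
If $N\ge6$, then every quasisymmetry $\xi\colon M_N\to M_N$ is the restriction of one of the $48$ isometries of the unit cube.
\end{theorem}

This is a consequence of a local statement of Liouville type.

\begin{theorem}\label{thm:local}
Let $N,N'\ge6$, and let $\xi\colon U\to U'$ be a quasisymmetry between non-empty, connected, relatively open sets $U\subseteq M_N$ and $U'\subseteq M_{N'}$. Then $N=N'$, and $\xi$ is the restriction of a similarity of $\R^3$ that permutes the coordinate directions and whose ratio is an integer power of $N$.
\end{theorem}

A non-elementary hyperbolic group acts on its boundary by quasisymmetries and with infinite orbits. So we obtain the following.

\begin{corollary}
The sponges $M_N$, $N\ge6$, are pairwise quasisymmetrically inequivalent. None of them is quasisymmetrically equivalent to the boundary of a hyperbolic group.
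\end{corollary}

The proof of Theorem~\ref{thm:local} has two independent halves. We say that $M_N$ has \emph{property} (U) if $\QS(W)$ is uniform for each weak tangent $W$ of $M_N$ (see Section~\ref{s:sponge}).

\begin{theorem}\label{thm:U}
If $N\ge6$, then $M_N$ has property {\rm (U)}.
\end{theorem}

\begin{theorem}\label{thm:reduce}
The conclusion of Theorem~\ref{thm:local} holds for all $N,N'\ge3$ such that $M_N$ and $M_{N'}$ have property {\rm (U)}.
\end{theorem}

Conversely, that conclusion for $N=N'$ implies (U), because it forces every quasisymmetry of a weak tangent to be a similarity. We do not know whether (U) holds for $N=3,4,5$. In particular, the case of the classical sponge remains open. Our proof of Theorem~\ref{thm:U} works only below conformal dimension $2$. It cannot apply to $M_3$ or $M_4$, which contain the product of an interval and a self-similar Cantor set of dimension at least $1$.

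We now describe the ideas. To a continuous function $u$ we attach the number of independent cohomology classes that vanish on all loops along which $u$ varies by at most $a$. Homeomorphisms preserve this number exactly, and it substitutes for a count of peripheral circles. Theorem~\ref{thm:U} follows from a length--area inequality for these numbers (Lemma~\ref{lem:area}). Counts of this kind, and their estimation by covers, are familiar from persistent homology \cite{CEHM}. Functions with summable powers of oscillations come from $\ell_p$-cohomology \cite{BP2}, and the passage from capacity bounds to distortion bounds follows Heinonen and Koskela \cite{HK}.

For Theorem~\ref{thm:reduce} we use the local reflection symmetries of the sponge. Under (U), the mirror of a quasisymmetric reflection that is close to a flat mirror must coincide with it. Diagonal mirrors cut the sponge in line segments, and the identity propagates along these segments. This yields an identity theorem and a stabilization theorem for quasisymmetries, analogous to Merenkov's results on Schottky maps \cite{Me}. As in \cite{BLM,BM2}, we apply them to blow-ups of $\xi$ and obtain a functional equation. In our case it involves a translation along a row of cubes instead of a Latt\`es map, and it forces $\xi$ to be affine.

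Section~\ref{s:sponge} collects the geometry of sponges, and Section~\ref{s:area} proves Theorem~\ref{thm:U}. Section~\ref{s:groups} treats quasisymmetries of weak tangents. In Sections~\ref{s:stable} and~\ref{s:unique} we deduce local statements from this. Theorems~\ref{thm:reduce}, \ref{thm:local} and~\ref{thm:global} are proved in Section~\ref{s:proofs}.

\section{Sponges, weak tangents, and mirrors}\label{s:sponge}

We fix $N\ge3$ and write $M=M_N$. Call the digits $0$ and $N-1$ \emph{extreme}. Then $M$ is the union of its \emph{children} $(M+d)/N$, where $d\in\{0,\dots,N-1\}^3$ has at least two extreme entries. By iteration we obtain the \emph{cells} of $M$. The convex hull of a cell is a cube of one of the \emph{grids} $N^{-j}\Z^3$, $j\ge0$. A cell contains the edges of its cube. It meets each face of the cube in a copy of a planar carpet $\Phi$, which we call a \emph{face} of the cell. Two cells of equal size are \emph{adjacent} if they share a face. A \emph{chain} is a sequence of cells in which consecutive members are equal or adjacent.

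Let $\mathcal C\subseteq[0,1]$ be the Cantor set of numbers that have an expansion in base $N$ with extreme digits only. Then $M$ contains $[0,1]\times\mathcal C\times\mathcal C$ and the two analogous sets in the other directions. These are the \emph{bundles} of $M$, and $\mathcal C^3$ is its \emph{core}. We use the same words for all cells. The core of each child of a cell lies in a bundle of that cell. We also note that
\begin{equation}\label{eq:diag}
M\cap\{x_2=x_3\}=\{(t,c,c): t\in[0,1],\ c\in\mathcal C\}.
\end{equation}

A \emph{sponge} is the image of $M$ under a homothety $x\mapsto\lambda x+a$, $\lambda>0$. It inherits cells and grids. A \emph{weak tangent} is a non-empty local Hausdorff limit $W$ of sponges whose ratios $\lambda$ tend to infinity. It has grids with meshes $sN^j$, $j\in\Z$, and is a union of cells of each of these sizes. Only finitely many patterns of cells of a given size occur in a ball of a given radius. Hence each sequence of weak tangents through $0$, or of sponges through $0$ with ratios tending to infinity, has a subsequence that converges to a weak tangent $W$. On each ball the terms of this subsequence eventually agree with images of $W$ under homotheties that tend to the identity.

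The letters $c$ and $C$ denote positive constants that may change from line to line, and $B(x,r)$ is an open Euclidean ball.

\begin{lemma}\label{lem:conn}
There is $L=L(N)\ge10$ with the following properties.
\begin{enumerate}[\rm (a)]
\item Two points $x,y$ of a sponge or weak tangent are joined in it by a path of diameter at most $L|x-y|$.
\item If $W$ is a weak tangent, $x\in W$ and $0\le r<R\le\infty$, then the shell $\{y\in W: r\le|y-x|\le R\}$ lies in a path-connected subset of $\{y\in W: r/L\le|y-x|\le LR\}$.
\item If $x_0,x_1,y_0,y_1\in W$ have mutual distances in $[r,5r]$, then $W\cap B(x_0,Lr)$ contains two paths from $\{x_0,x_1\}$ to $\{y_0,y_1\}$ at distance at least $r/L$ from each other.
\end{enumerate}
\end{lemma}

\begin{proof}
The cells of a given size whose cubes contain a given point are connected by chains of such cells. Among the children of one cell, this is seen by changing digits to extreme ones where possible. The general case follows by induction, since adjacent cells are mirror images of each other. Cells are path-connected, and (a) follows.

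For (b) it suffices to treat $R=2r$ and to concatenate. Let $y,y'$ lie in the shell, and choose a mesh $s\in(r/(10N),r/10]$. By the first paragraph, applied to cells of size about $5r$, there is a chain of cells of side $s$ from $y$ to $y'$ in $B(x,Cr)$. The edges of these cells form a graph that stays connected when any one vertex is deleted. The edges that meet $B(x,s/4)$ have a common vertex. So we can join $y$ and $y'$ to the graph within their own cells, and then to each other outside $B(x,s/4)$.

By (b) no point separates $W$. The topological version of Menger's theorem \cite{Wh} therefore gives two disjoint arcs in (c). By (a), such arcs persist under small perturbations of $W$ and the four points. The uniform bounds follow by rescaling to $r=1$ and using the compactness noted above.
\end{proof}

Let $X$ be a sponge or weak tangent, $P$ a plane, $R$ the reflection in $P$, and $B$ a ball centered on $P$. We call $P$ a \emph{mirror of $X$ in $B$} if $R$ preserves $X\cap B$, and if for some grid with mesh at least the radius of $B$ the plane $P$ contains a face or two diagonally opposite edges of a grid cube. In the second case the mirror is \emph{diagonal}. A \emph{mirror of $W$} is a mirror in all balls centered on it. For such a mirror, let $h$ be the signed distance to $P$, and put
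$$
\Pi=W\cap P,\qquad W^\pm=W\cap\{\pm h>0\}.
$$
By looking at a cell that contains $a\in\Pi$, we see that for all $r>0$
\begin{equation}\label{eq:thick}
\diam(\Pi\cap B(a,r))\ge cr,\qquad W\cap B(a,r)\cap\{\pm h\ge cr\}\ne\emptyset.
\end{equation}

\begin{lemma}\label{lem:sides}
The set $M^\circ=M\cap(0,1)^3$ is connected and dense in $M$. The sides $W^\pm$ of a mirror of a weak tangent are connected.
\end{lemma}

\begin{proof}
For a cell $\sigma$, let $T(\sigma)$ be the part of its bundles inside its open cube. Changing one coordinate at a time shows that $T(\sigma)$ is connected, and it meets $T(\tau)$ for each child $\tau$. So the union of all $T(\sigma)$ is a connected subset of $M^\circ$ that is dense in $M$. The same argument applies to $M\cap\{x_2>x_3\}$, where one begins by increasing $x_2$ and decreasing $x_3$.

Thus each cell of $W$ meets $W^+$ in a connected set, possibly empty. Join two points of $W^+$ by a chain, and reflect those of its cells that lie in $\{h\le0\}$. In the new chain, consecutive cells have a common point in $W^+$.
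\end{proof}

An \emph{open quasisymmetry} is a quasisymmetric embedding of a relatively open subset of one sponge into another whose image is relatively open. By Lemma~\ref{lem:conn}(a), such a map $f$ sends a ball about $x$, well inside its domain, onto a set that contains a ball of comparable diameter about $f(x)$. Hence non-constant limits of open $\eta$-quasisymmetries are open.

We will often use the following consequence of this fact and the Arzel\`a--Ascoli theorem (see \cite[Chapter~10]{He}). Let $X_n\to W$ and $X_n'\to W'$, and let $f_n\colon X_n\cap B(0,\rho_n)\to X'_n$ be $\eta$-quasisymmetric embeddings with open images, where $\rho_n\to\infty$. Suppose the sequence is \emph{normalized}: there are points $a_n,b_n$ such that $a_n,b_n,f_n(a_n),f_n(b_n)$ stay bounded, while $|a_n-b_n|$ and $|f_n(a_n)-f_n(b_n)|$ stay away from $0$. Then a subsequence converges locally uniformly to an $\eta$-quasisymmetry of $W$ onto $W'$. We pass to such subsequences without further mention.

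\section{A length--area inequality and proof of Theorem~\ref{thm:U}}\label{s:area}

Let $W$ be a weak tangent. By a \emph{class} we mean a linear functional on the singular homology group $H_1(W;\F_2)$. For a continuous function $u\colon W\to\R$ and a set or loop $E$, put $\osc_Eu=\diam u(E)$. For $a>0$ let $H_u(a)$ be the space of classes that vanish on all loops $\ga$ with $\osc_\ga u\le a$. Define
$$
b_u(a)=\dim H_u(a),\qquad \|u\|=\int_0^\infty b_u(a)^{1/2}\,da.
$$
Clearly $\|u\circ f\|=\|u\|$ for every homeomorphism $f$ of $W$.

\begin{lemma}\label{lem:area}
Let $u,v\colon W\to[0,1]$ be continuous. Suppose that the image of $(u,v)\colon W\to\R^2$ is a compact set of area zero, and that $(u,v)$ maps some loop into $\partial[0,1]^2$ with odd degree. Then $\|u\|\,\|v\|\ge1$.
\end{lemma}

\begin{proof}
Let $A_s$ be the space of classes that vanish on all loops disjoint from $u^{-1}(s)$. Define $B_t$ in the same way for $v$. We claim that for each finite-dimensional space $V$ of classes
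\begin{equation}\label{eq:rank}
\int_\R\dim(V\cap A_s)\,ds\le\int_0^\infty\dim(V\cap H_u(a))\,da.
\end{equation}
All integrands here and below are Borel, since $V$ is finite and $\{s:\alpha\in A_s\}$ is closed for each class $\alpha$.

Fix $\eps>0$. Loops define elements of the dual space $V^*$, and they span it. The loops with $\osc u\le j\eps$ span a subspace of codimension $\dim(V\cap H_u(j\eps))$. Choose a basis $\ga_1,\ga_2,\dots$ of $V^*$ by taking as many independent loops as possible with $\osc u\le\eps$, then with $\osc u\le2\eps$, and so on. Then
$$
\sum_i\osc_{\ga_i}u\le\eps\dim V+\eps\sum_{j\ge1}\dim(V\cap H_u(j\eps)).
$$
A class in $V\cap A_s$ vanishes on $\ga_i$ unless $s\in u(\ga_i)$. So $\dim(V\cap A_s)$ is at most the number of $i$ with $s\in u(\ga_i)$. Integrating in $s$ and letting $\eps\to0$ gives \eqref{eq:rank}.

Apply \eqref{eq:rank} to $V\cap B_t$, and then its analog for $v$ to $V\cap H_u(a)$. This yields
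\begin{align*}
\iint\dim(V\cap A_s\cap B_t)\,ds\,dt
&\le\iint\dim(V\cap H_u(a)\cap H_v(a'))\,da\,da'\\
&\le\iint b_u(a)^{1/2}\,b_v(a')^{1/2}\,da\,da'=\|u\|\,\|v\|.
\end{align*}

Let $E\subseteq(0,1)^2$ be a compact set that misses the image of $(u,v)$. For $(s,t)\in E$ let $\alpha_{s,t}$ be the class that assigns to a loop $\ga$ the winding number modulo $2$ of $(u,v)\circ\ga$ about $(s,t)$. It lies in $A_s\cap B_t$, and it is non-zero by hypothesis. It is locally constant in $(s,t)$, so these classes span a finite-dimensional space $V$. Hence the area of $E$ is at most $\|u\|\,\|v\|$. This area can be taken arbitrarily close to $1$.
\end{proof}

Upper bounds for $b_u$ come from covers.

\begin{lemma}\label{lem:cover}
Suppose $W$ is covered by finitely many closed connected sets, at most one of them unbounded, on each of which $\osc u<a/2$. Then $b_u(a)$ is at most the first Betti number of the intersection graph of the cover.
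\end{lemma}

\begin{proof}
Enlarge the sets to open path-connected sets $U_i$ with the same intersection graph and $\osc_{U_i}u\le a/2$. Choose a point in each $U_i$. Whenever $U_i$ meets $U_j$, join the two points by a path in $U_i\cup U_j$. This maps the graph into $W$. By subdivision, every loop in $W$ is homologous to the image of a cycle of the graph plus a sum of loops, each contained in one of the connected sets $U_i\cup U_j$. Classes in $H_u(a)$ vanish on the latter loops. So they are determined by their values on the cycles of the graph.
\end{proof}

The next lemma is the only place where the size of $N$ matters.

\begin{lemma}\label{lem:cutoff}
Let $N\ge6$. After increasing $L$, there are $p\in(1,2)$ and $C$ such that for all $x\in W$ and $r>0$ there is a continuous $\chi\colon W\to[0,1]$ with $\chi=1$ on $B(x,r)$, $\chi=0$ outside $B(x,Lr)$, and
$$
\sum_\sigma(\osc_\sigma\chi)^p\le C,
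$$
where the sum is over all cells of side at most $r$.
\end{lemma}

\begin{proof}
Put $T=N-2+2/(N-1)$, so $T>4$. Give each extreme digit the weight $a_0=1/((N-1)T)$ and each other digit the weight $a_1=1/T$. The weights add up to $1$. Let $\varphi$ be the distribution function of the corresponding self-similar measure on $[0,1]$. Exactly $8(N-1)$ children of $M$ have an extreme first digit, and $4(N-2)$ do not. So the sum of $(\osc_\sigma\varphi(x_1))^p$ over the cells of $M$ of side $N^{-j}$ equals $\theta(p)^j$, where
$$
\theta(p)=8(N-1)a_0^p+4(N-2)a_1^p.
$$
Since $\theta(2)=4/T<1$, we can fix $p\in(1,2)$ with $\theta(p)<1$.

Take the grid with mesh in $[r,Nr)$ and a block of $3\times3\times3$ cubes whose middle cube contains $x$. For each coordinate take the function that is $1$ on the projection of the block and decreases to $0$ by a copy of $\varphi$ across each of the two neighboring grid intervals. Let $\chi$ be the product of these three functions.
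\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:U}]
Let $f\in\QS(W)$. In this proof, $C$ and $K$ depend only on $N$. By \cite[Theorem~10.19]{He} it suffices to show that
\begin{equation}\label{eq:weak}
|x-y|\le|x-z|\quad\text{implies}\quad|f(x)-f(y)|\le C|f(x)-f(z)|.
\end{equation}
Put $r=|x-z|>0$, $\rho=L|f(x)-f(z)|$ and $K=100L^5$. Suppose that $|f(x)-f(y)|>L^2K^n\rho$ for some $n\ge1$. We have to bound $n$.

\smallskip\emph{Step 1: a function $g$ with $\|g\|\le Cn^{-1/2}$.}
For $1\le i\le n$ let $\chi_i$ be the function from Lemma~\ref{lem:cutoff} with center $f(x)$ and radius $r_i=K^i\rho$. Put $g=(\chi_1+\dots+\chi_n)/n$, $r_0=0$ and $r_{n+1}=\infty$. Let $A(s,t)$ be the closure of the connected set that Lemma~\ref{lem:conn}(b) provides for the shell about $f(x)$ with radii $s<t$.

The sets $A(r_i,r_{i+1})$, $0\le i\le n$, cover $W$. Only consecutive ones meet, and on each of them $\osc g\le2/n$. So $b_g(a)=0$ for $a>4/n$ by Lemma~\ref{lem:cover}.

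Now let $a\le4/n$. The function $g$ is constant on each of the disjoint sets $A(L^2r_i,r_{i+1}/L)$, $0\le i\le n$. The rest of $W$ lies in the shells with radii $r_i/L$ and $L^2r_i$, $1\le i\le n$. Cover the $i$-th shell by at most $C$ cells of side comparable to $r_i$ on which only $\chi_i$ varies. Replace each cell with $\osc g\ge a/2$ by its children, and repeat until no such cell is left. By Lemma~\ref{lem:cutoff} this produces at most $C(na)^{-p}$ cells for each $i$. Each of them meets boundedly many cells of the cover of equal or larger size, and at most two of the sets $A(\cdot,\cdot)$. So the intersection graph has at most $Cn(na)^{-p}$ edges. As $p<2$,
$$
\|g\|\le\int_0^{4/n}\big(Cn(na)^{-p}\big)^{1/2}\,da\le Cn^{-1/2}.
$$

\smallskip\emph{Step 2: a transversal function $u$ with $\|u\|\le C$.}
By Lemma~\ref{lem:conn} there is a path from $f(x)$ to $f(z)$ on which $g=1$, and an unbounded path-connected set containing $f(y)$ on which $g=0$. Let $E$ and $F$ be their preimages under $f$, and put $v=g\circ f$. Choose $y_0,y_1\in F$ at distances $2r$ and $3r$ from $x$. Lemma~\ref{lem:conn}(c) gives paths $\ga_0,\ga_1\subseteq B(x,Lr)$ from $\{x,z\}$ to $\{y_0,y_1\}$ with $\dist(\ga_0,\ga_1)\ge r/L$.

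Cover $\ga_1$ by at most $C$ balls of radius $r/(2L^2)$ centered on $\ga_1$, and let $u$ be the maximum of the corresponding functions $\chi$. Then $u=1$ on $\ga_1$ and $u=0$ on $\ga_0$. We can cover $W$ by one closed connected set on which $u=0$ and at most $C$ cells of side comparable to $r$. Subdividing as in Step~1, we get $b_u(a)\le Ca^{-p}$. Also $b_u(a)=0$ for $a\ge1$. Hence $\|u\|\le C$.

\smallskip\emph{Step 3: the image of $(u,v)$ has area zero.}
Both functions have compact support, and $\sum_\sigma(\osc_\sigma u)^2<\infty$, where $\sigma$ runs over the cells of side at most $1$. The same holds for $g$, and we claim that it holds for $v$. Indeed, the continuum $f(\sigma)$ is covered by boundedly many cells $\tau$ of side comparable to its diameter, and $\osc_\sigma v$ is at most the sum of the numbers $\osc_\tau g$. Since $f^{-1}$ is quasisymmetric, each $\tau$ occurs for boundedly many $\sigma$. This last bound depends on $f$, but we need only finiteness.

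The area of the image is at most $\sum\osc_\sigma u\cdot\osc_\sigma v$, summed over the cells of any one size. By the Cauchy--Schwarz inequality this tends to $0$ with the size.

\smallskip
The paths $\ga_0$ and $\ga_1$, together with paths in $E$ and $F$, form a loop that $(u,v)$ maps into $\partial[0,1]^2$ with degree $\pm1$. By Lemma~\ref{lem:area},
$$
1\le\|u\|\,\|v\|=\|u\|\,\|g\|\le Cn^{-1/2}.
$$
So $n\le C$, and \eqref{eq:weak} follows.
\end{proof}

\section{Quasisymmetries of weak tangents}\label{s:groups}

From now on $N\ge3$ is arbitrary, and we assume that $M$ has property (U). Let $W$ be a weak tangent. By the Arzel\`a--Ascoli theorem, $\QS(W)$ is a locally compact group for the topology of locally uniform convergence. A subset has compact closure if it keeps two given points in a bounded set and at a definite distance from each other.

\begin{lemma}\label{lem:td}
If $\mathcal K\subseteq\QS(W)$ is compact and $x\in W$, then $\mathcal Kx$ is totally disconnected.
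\end{lemma}

\begin{proof}
We first recall why the group is totally disconnected (compare \cite{Br}). If $f\ne\mathrm{id}$, there is a small square $\ga\subseteq W$, made of four edges of a cell, with $f(\ga)\cap\ga=\emptyset$. Since $W$ has topological dimension one, there is a continuous map $\theta\colon W\to S^1$ that is a homeomorphism on $\ga$ and constant on $f(\ga)$. The degree of $\theta\circ g|\ga$ is a locally constant function of $g$, and it separates $f$ from the identity.

By van Dantzig's theorem, $\QS(W)$ has compact open subgroups $H$ in every neighborhood of the identity. The set $\mathcal Kx$ is covered by finitely many $H$-orbits of its points. These orbits are compact and pairwise disjoint, and their diameters are as small as we like if $H$ is small.
\end{proof}

\begin{lemma}\label{lem:iterate}
Let $A\subseteq W$ satisfy $\diam(A_r)\ge cr$ for all large $r$, where $A_r=A\cap B(0,r)$. Let $\ga\in\QS(W)$ and $\sup_{a\in A}|\ga(a)-a|<\infty$. Then
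$$
\sup_{k\in\Z}\ \sup_{a\in A_r}|\ga^k(a)-a|=o(r)\quad\text{as }r\to\infty.
$$
In particular, the group generated by $\ga$ has compact closure.
\end{lemma}

\begin{proof}
All powers of $\ga$ are $\eta$-quasisymmetric. So for large $r$, $a\in A_r$ and $j\in\Z$,
\begin{equation}\label{eq:step}
|\ga^{j+1}(a)-\ga^j(a)|=|\ga^j(\ga(a))-\ga^j(a)|\le\eta(C/r)\diam\ga^j(A_r).
\end{equation}
In particular, the diameters of $\ga^j(A_r)$ and $\ga^{j+1}(A_r)$ have ratio $1+o(1)$, uniformly in $j$.

Suppose the claim fails. Then there are $\eps\in(0,c/4)$, $r_n\to\infty$, $a_n\in A_{r_n}$ and $k_n\in\Z$ with $|\ga^{k_n}(a_n)-a_n|\ge\eps r_n$. Choose $a_n$ and $k_n$ with $|k_n|$ minimal. Rescale by $1/r_n$, so that $W/r_n\to W'$ and $a_n/r_n\to a$. The rescaled maps $\ga^j$ with $|j|<|k_n|$ move the points of $A_{r_n}/r_n$ by less than $\eps$. They are therefore normalized, and all their limits lie in one compact set $\mathcal K\subseteq\QS(W')$.

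By \eqref{eq:step}, the steps of the sequence $\ga^j(a_n)/r_n$, as $j$ runs from $0$ to $k_n$, tend to $0$ uniformly. So these finite sets subconverge to a continuum of diameter at least $\eps$ in $\mathcal Ka$. This contradicts Lemma~\ref{lem:td}.
\end{proof}

In the next two lemmas, $R$ is the reflection in a mirror of $W$.

\begin{lemma}\label{lem:orbit}
Let $K\subseteq\QS(W)$ be a compact group normalized by $R$. If some $K$-orbit lies in $W^+$, then $K$ preserves $W^+$, $W^-$ and $\Pi$.
\end{lemma}

\begin{proof}
The set $O=\{x: Kx\subseteq W^+\}$ is open and non-empty. Let $y\in\partial O$. Then $h\ge0$ on $Ky$, and $Ky$ contains a point of $\Pi$. The reflection $R$ permutes the $K$-orbits and fixes this point, so it preserves $Ky$. Hence $h=0$ on $Ky$, and $y\in\Pi$. As $W^+$ is connected, $O=W^+$. So $K$ preserves $W^+$, and also $W^-=R(W^+)$.
\end{proof}

\begin{lemma}\label{lem:invol}
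Let $S\in\QS(W)$ be an involution. Suppose $W=Z^+\cup Z^-$, where $Z^\pm$ are closed sets that $S$ interchanges, and $S$ fixes each point of $Z^+\cap Z^-$. If $\pm h$ is bounded below on $Z^\pm$ for both signs, then $\pm h\ge0$ on $Z^\pm$.
\end{lemma}

\begin{proof}
If $b$ is a fixed point of an $\eta$-quasisymmetric involution $S$ and $a\ne b$, then $t=|S(a)-b|/|a-b|$ satisfies $t\le\eta(1/t)$, and so does $1/t$. Hence
\begin{equation}\label{eq:invol}
|a-b|/C\le|S(a)-b|\le C|a-b|,\qquad C=\max\{1,\eta(1)\}.
\end{equation}
By \eqref{eq:thick} and Lemma~\ref{lem:conn}(a), each $a\in\Pi$ lies within bounded distance of a path of bounded diameter from $Z^+$ to $Z^-$, and hence of a fixed point of $S$. So $\ga=SR$ has bounded displacement on $\Pi$. By Lemma~\ref{lem:iterate} the closure $K$ of the group generated by $\ga$ is compact. It is normalized by $R$, since $R\ga R=\ga^{-1}$.

For large $r$ choose $y\in W\cap B(0,r)$ with $h(y)\ge cr$. By Lemma~\ref{lem:iterate} and uniform quasisymmetry, there are $C_1,c_1>0$ independent of $k$ and $r$ such that $|\ga^k(y)|\le C_1r$, and $|\ga^k(y)-\ga^k(a)|\ge c_1r$ for all $a\in\Pi\cap B(0,2C_1r)$. These points $a$ are moved by $o(r)$. So $\dist(\ga^k(y),\Pi)\ge c_2r$. Applying Lemma~\ref{lem:conn}(a) to $\ga^k(y)$ and its mirror image, we get $|h(\ga^k(y))|\ge c_3r$ for all $k\in\Z$.

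A point at which $|h|$ is large lies in $Z^\pm$ if and only if it lies in $W^\pm$. Since $R$ interchanges $W^\pm$ and $S$ interchanges $Z^\pm$, the points $\ga^k(y)$ and $\ga^{k+1}(y)$ lie on the same side. Thus $Ky\subseteq W^+$.

By Lemma~\ref{lem:orbit}, $S=\ga R$ interchanges $W^+$ and $W^-$. So these connected sets contain no fixed point of $S$, and they miss $Z^+\cap Z^-$. It follows that $W^-$ misses $Z^+$ and that $W^+$ misses $Z^-$.
\end{proof}

We also need two known planar results. If the peripheral circles of a carpet in the $2$-sphere are uniformly relatively separated uniform quasicircles, then a quasiconformal homeomorphism of the sphere maps it onto a round carpet \cite{Bo2}. Every quasisymmetry between round carpets of area zero is the restriction of a M\"obius transformation, possibly orientation-reversing \cite{BKM}.

\begin{lemma}\label{lem:flat}
Let $\Gamma\subseteq W$ be a line or a weak tangent of the planar carpet $\Phi$. If $\ga\in\QS(W)$ preserves $\Gamma$ and has bounded displacement on $\Gamma$, then it fixes $\Gamma$ pointwise.
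\end{lemma}

\begin{proof}
Suppose $\Gamma$ is a line. Then $\ga$ is increasing on $\Gamma$, and its powers have compact closure by Lemma~\ref{lem:iterate}. For $a\in\Gamma$ the sequence $\ga^k(a)$ is monotone and bounded, so $|\ga^k(\ga(a))-\ga^k(a)|\to0$. Compactness forces $\ga(a)=a$.

In the second case, $\Gamma\cup\{\infty\}$ is a carpet of area zero in the sphere. Its complementary components are squares and at most one quadrant or half-plane, and they are uniformly relatively separated. The map $\ga$ extends to a quasisymmetry of this carpet in the chordal metric. By the results just quoted, it is conjugate to a M\"obius transformation of a round carpet. There are arbitrarily large peripheral squares. By bounded displacement and relative separation, $\ga$ preserves each large one together with its orientation. A M\"obius transformation that preserves three disks with disjoint closures, and the orientations of their boundaries, is the identity.
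\end{proof}

\section{Stability of mirrors}\label{s:stable}

To pass from weak tangents to local statements, we use a standard selection of points. Let $\delta_n\ge0$ be functions on subsets of $\R^3$ with $\eps_n=\sup\delta_n\to0$, and suppose $\delta_n(y_n)>0$. Then there are points $z_n$ with $|z_n-y_n|\to0$ and numbers $k_n\to\infty$ such that
\begin{equation}\label{eq:pick}
t_n:=\delta_n(z_n)>0\quad\text{and}\quad\delta_n\le2t_n\text{ on }B(z_n,k_nt_n).
\end{equation}
Indeed, put $k_n=\eps_n^{-1/2}$, start at $y_n$, and move to a point that violates \eqref{eq:pick} as long as there is one. The value of $\delta_n$ more than doubles at each move. So the process stops, and the total distance traveled is at most $2k_n\eps_n$.

Given a plane $P$ with signed distance $h$ and a set $\Gamma\subseteq P$, we say that a map $g$ \emph{respects the sides} on a set $E$ if $\pm h(g(z))\ge0$ whenever $z\in E$ and $\pm h(z)\ge0$. We call $g$ \emph{rigid} on $E$ if, in addition, it fixes each point of $\Gamma\cap E$ in its domain.

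\begin{proposition}\label{prop:stable}
Let sponges $X_n\ni0$ converge to a sponge or weak tangent $X$. Let $P$ be a mirror of each $X_n$ in a ball $B$ centered at $0$. Suppose the open $\eta$-quasisymmetries $g_n\colon X_n\cap B\to X_n$ converge uniformly to an embedding $g$. Assume that one of the following holds:
\begin{enumerate}[\rm (i)]
\item $\Gamma=P$, and $P\cap B$ lies in the common face of the cubes of two adjacent cells of $X_n$;
\item $P$ is diagonal, $\Gamma\subseteq P$ is a line through $0$ with $\Gamma\cap B\subseteq X_n$, and $g_n(0)=0$.
\end{enumerate}
Let $B'\subseteq B$ be a closed ball centered at $0$ with $g(X\cap B')\subseteq B$. If $g$ is rigid on $B$, then $g_n$ is rigid on $B'$ for all large $n$.
\end{proposition}

\begin{proof}
Choose a slightly larger closed ball $B''$ with the same properties as $B'$.

\smallskip\emph{Step 1: $g_n$ respects the sides on $B''$ for large $n$.}
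The map $S_n=g_nRg_n^{-1}$ is an involution of the image of $g_n$, and it is quasisymmetric with a distortion function independent of $n$. It interchanges the relatively closed sets $Z_n^\pm=g_n(\{\pm h\ge0\})$ and fixes their intersection pointwise.

For large $n$ the image of $g_n$ contains the part of $X_n$ in a fixed neighborhood of $g(X\cap B'')$ in $B$. On this part, put $\delta_n(z)=|h(z)|$ if $z\in Z_n^+$ and $h(z)<0$, or if $z\in Z_n^-$ and $h(z)>0$. Put $\delta_n(z)=0$ otherwise. Since $g$ respects the sides, $\sup\delta_n\to0$.

If the assertion fails for infinitely many $n$, choose $z_n,t_n$ as in \eqref{eq:pick} and rescale by $x\mapsto(x-z_n)/t_n$. The sponges converge to a weak tangent $W$, and the planes converge to a mirror of $W$ at distance $1$ from the origin. After rescaling, $\pm h\ge-2$ on $Z_n^\pm\cap B(0,k_n)$. As in the proof of Lemma~\ref{lem:invol}, $S_n$ has a fixed point at bounded distance from the origin. So the maps $S_n$ are normalized by \eqref{eq:invol}.

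In the limit we get an involution $S\in\QS(W)$ and closed sets $Z^\pm$ that cover $W$, are interchanged by $S$, and satisfy $\pm h\ge-2$ on $Z^\pm$. Every path from $Z_n^+$ to $Z_n^-$ in the image of $g_n$ meets a fixed point of $S_n$. So $S$ fixes $Z^+\cap Z^-$ pointwise, by Lemma~\ref{lem:conn}(a). But for one choice of sign we have $0\in Z^\pm$ and $\pm h(0)=-1$. This contradicts Lemma~\ref{lem:invol}.

\smallskip\emph{Step 2: $g_n$ fixes $X_n\cap\Gamma\cap B'$ for large $n$.}
By Step~1, $g_n$ maps $X_n\cap\Gamma\cap B''$ into $P$. In case (ii) the image is connected and contains $0$, so it lies in $\Gamma$ by \eqref{eq:diag}. Put $\delta_n(z)=|g_n(z)-z|$ on $X_n\cap\Gamma\cap B''$. Again $\sup\delta_n\to0$.

If the assertion fails, choose $z_n,t_n$ and rescale as before. The rescaled maps $g_n$ move the points of $\Gamma\cap B(0,k_n)$ in their domains by at most $2$, so they are normalized. Their limit $\ga\in\QS(W)$ respects the sides. It preserves the limit of the sets $X_n\cap\Gamma$, which is a weak tangent of $\Phi$ or a line, and has bounded displacement there. It moves the origin by $1$. This contradicts Lemma~\ref{lem:flat}.
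\end{proof}

\section{Unique continuation and stabilization}\label{s:unique}

Identify a cell $\sigma$ of a sponge $X$ with $M$. An \emph{axis} of $\sigma$ is a line $\ell=\R\times\{(c,c')\}$, where $c,c'\in\mathcal C$ are not $N$-adic rationals and their digits agree from some place on. Axes in the other two directions are defined in the same way. The axes are dense in the bundles.

An axis runs through a row of small grid cubes. It avoids their lateral faces and lies in a common diagonal plane $P$ of these cubes. So $P$ is a mirror of $X$ in a small ball about each point of $\ell\cap X$. In the next lemma, rigidity refers to this plane and to $\Gamma=\ell$. The \emph{cross-section} at $x=(t,c,c')$ is the set $\{t\}\times\mathcal C\times\mathcal C$. Near $x$ it is symmetric in $P$, and for all small $r$ it has points in $B(x,r)$ whose distance to $P$ is comparable to $r$.

\begin{lemma}\label{lem:axis}
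Let $g\colon U\to X'$ be an open quasisymmetry, $U\subseteq X$, and let $I\subseteq U$ be an open segment of an axis $\ell$. Suppose the sponges $X$ and $X'$ agree near $I$. Assume that for some $x\in I$:
\begin{enumerate}[\rm (a)]
\item $g$ fixes all points of the cross-section at $x$ that are close to $x$;
\item there are $x_n\in I\setminus\{x\}$ with $x_n\to x$ and $\langle g(x_n)-x,x_n-x\rangle\ge0$.
\end{enumerate}
Then $g$ fixes $I$ pointwise.
\end{lemma}

\begin{proof}
Let $J$ be the set of points of $I$ near which $g$ is rigid. It is open in $I$. We show that it is non-empty and closed.

In both cases we blow up $g$ at fixed points on $I$. We obtain normalized maps $g_n$ that fix $0$ and converge to some $\ga\in\QS(W)$. Here $W$ has a diagonal mirror, and by \eqref{eq:diag} the component of $\Pi$ containing $0$ is a line, which we again call $\ell$. Let $K$ be the closure of the group generated by $\ga$ and $R\ga R$. It is normalized by $R$. We will check:
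\begin{equation}\label{eq:star}
\begin{gathered}
\text{$K$ is compact, some $K$-orbit lies in $W^+$,}\\
\text{and $\langle\ga(w),w\rangle\ge0$ for some $w\in\ell\setminus\{0\}$.}
\end{gathered}
\end{equation}
Given \eqref{eq:star}, Lemma~\ref{lem:orbit} shows that $\ga$ preserves $W^\pm$ and $\Pi$. So it preserves $\ell$, and it is increasing there. As in Lemma~\ref{lem:flat}, compactness of $K$ forces $\ga$ to fix $\ell$ pointwise. Thus $\ga$ is rigid on $W$. By Proposition~\ref{prop:stable}, $g_n$ is then rigid on $B(0,2)$ for large $n$.

\smallskip\emph{$J$ is non-empty.} Blow up at $x$ by the factors $1/|x_n-x|$. The maps are normalized by (a). Both $\ga$ and $R\ga R$ fix the limit of the cross-sections, which contains $0$ and a point of $W^+$. Together with (b) this gives \eqref{eq:star}. Hence $x\in J$.

\smallskip\emph{$J$ is closed.} Suppose $y_n\in J$ converge to $y\in I\setminus J$. Let $r_n$ be the largest radius such that $g$ is rigid on $B(y_n,r_n)$. Then $0<r_n\le|y_n-y|$. Blow up at $y_n$ by the factors $1/r_n$. The maps $g_n$ fix $\ell\cap B(0,1)$, so they are normalized. Both $\ga$ and $R\ga R$ are rigid on $B(0,1)$. So $K$ fixes a segment and is compact, and $0$ has a $K$-invariant open neighborhood $V\subseteq W\cap B(0,1)$.

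Every point of $\Pi$ is a limit of points from both sides. So a homeomorphism of $V$ that respects the sides preserves $V\cap W^+$ and $V\cap W^-$. This applies to the generators of $K$, to their products, and to limits of these products. Hence \eqref{eq:star} holds, and $g$ is rigid on $B(y_n,2r_n)$ for large $n$. This contradicts the choice of $r_n$.
\end{proof}

\begin{lemma}\label{lem:cell}
Let $g\colon U\to X'$ be an open quasisymmetry, $U\subseteq X$. Let $\sigma,\sigma'\subseteq U$ be adjacent cells of both $X$ and $X'$. Suppose $g$ fixes their common face pointwise, and that near each interior point of this face $g$ maps $\sigma$ into $\sigma$. Then $g$ is the identity on $\sigma$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:axis} to the axes of $\sigma$ that are perpendicular to the common face, with $x$ on the face. By continuity, $g$ fixes the corresponding bundle, and hence the core of $\sigma$.

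Now suppose $g$ fixes the core of some cell $\tau\subseteq\sigma$. Each axis of $\tau$ contains a core point $x$ in the open cube of $\tau$. Conditions (a) and (b) hold at $x$, with $x_n$ in the core. So $g$ fixes all three bundles of $\tau$, and hence the cores of all children of $\tau$. By induction $g$ fixes a dense subset of $\sigma$.
\end{proof}

We can now prove the two results that are needed in the last section.

\begin{proposition}\label{prop:identity}
Let $X$ and $X'$ be sponges whose sufficiently fine grids coincide. Let $U\subseteq X$ be open and connected, and let $g\colon U\to X'$ be an open quasisymmetry. If $g$ is the identity on a non-empty open subset of $U$, then it is the identity on $U$.
\end{proposition}

\begin{proof}
Any two points of $U$ are joined by chains of arbitrarily small cells in $U$. So let $\sigma',\sigma\subseteq U$ be small adjacent cells, and suppose $g$ is the identity on $\sigma'$. Then $\sigma'$ is a cell of $X'$. Consider the points of $\sigma\setminus\sigma'$ near an interior point of the common face. Their images are near the same point, and they are not in $\sigma'$ because $g$ is injective. So they lie in the open cube of $\sigma$. Hence $\sigma$ is a cell of $X'$, and $g$ is the identity on $\sigma$ by Lemma~\ref{lem:cell}.
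\end{proof}

\begin{proposition}\label{prop:stabilize}
Let $U\subseteq M$ be open and non-empty, and let $g_n\colon U\to M$ be open $\eta$-quasisymmetries that converge uniformly to the identity. Then there is a cell on which $g_n$ is the identity for all large $n$.
\end{proposition}

\begin{proof}
Choose two adjacent cells in $U$ and an interior point of their common face. By Proposition~\ref{prop:stable}(i), there is a ball about this point on which all $g_n$ with large $n$ respect the sides of the face and fix the face pointwise. Apply Lemma~\ref{lem:cell} to two small cells in this ball that are adjacent across the face.
\end{proof}

\section{Proofs of Theorems~\ref{thm:reduce}, \ref{thm:local} and~\ref{thm:global}}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:reduce}]
Write $M'=M_{N'}$. For a cell $\sigma\subseteq U$ let $\iota_\sigma\colon M\to\sigma$ be the homothety. Choose a map $A_\sigma(x)=(N')^mx+a$ with $m\ge0$ and $a\in\Z^3$ such that
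$$
\xi_\sigma=A_\sigma\circ\xi\circ\iota_\sigma\colon M\to A_\sigma(M')
$$
satisfies $1\le\diam\xi_\sigma(M)<N'$ and $\xi_\sigma(0)\in[0,1]^3$. These maps have the same distortion function as $\xi$. All the sponges $A_\sigma(M')$ have the same fine grids as $M'$.

\smallskip\emph{Step 1: there are only finitely many maps $\xi_\sigma$.}
Otherwise, there is a sequence $\xi_n$ of distinct maps of this form that converges uniformly to a quasisymmetric embedding $\xi_\infty$. We may assume that all target sponges agree on a large ball containing the images. The map $\xi_\infty$ is open on $M^\circ$. So the maps $\xi_\infty^{-1}\circ\xi_n$ are defined on a fixed open subset of $M^\circ$ for large $n$, and they converge to the identity there.

By Proposition~\ref{prop:stabilize}, $\xi_n$ and $\xi_{n+1}$ agree on a cell if $n$ is large. Proposition~\ref{prop:identity}, applied to $\xi_{n+1}\circ\xi_n^{-1}$ on the connected open set $\xi_n(M^\circ)$, gives $\xi_n=\xi_{n+1}$. This is a contradiction. Let $q$ be the number of distinct maps $\xi_\sigma$.

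\smallskip\emph{Step 2: $\xi$ is affine on long edges.}
Consider a straight row of one or more adjacent cells in $U$, and let $e$ be one of its four edges in the direction of the row. For large $n$, the subcells of side $N^{-n}$ along $e$ form a row $\sigma_1,\dots,\sigma_k$ with $k\ge cN^n$.

By Step~1 there are $i<j\le q+1$ with $\xi_{\sigma_i}=\xi_{\sigma_j}$. Let $w$ be the vector with $\sigma_j=\sigma_i+w$, and put $A=A_{\sigma_j}^{-1}A_{\sigma_i}$. Then
\begin{equation}\label{eq:rel}
\xi(z+w)=A(\xi(z))
\end{equation}
for $z\in\sigma_i$. Let $T$ be the part of $M$ in the open box spanned by $\sigma_1,\dots,\sigma_{k-(j-i)}$. It is open and connected, and $T+w$ is open in $M$. Both sides of \eqref{eq:rel} are open quasisymmetries on $T$. Compose one with the inverse of the other and apply Proposition~\ref{prop:identity}. This shows that \eqref{eq:rel} holds on $T$, and so on its closure.

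The ratio of the homothety $A$ is a power of $N'$. If it is not $1$, then iterating \eqref{eq:rel} shows that some $\xi(\sigma_l)$ has diameter at most $C(N')^{-k/q}$. On the other hand, $\xi^{-1}$ is H\"older continuous \cite[Chapter~11]{He}, so these diameters are at least $cN^{-Cn}$. Since $k\ge cN^n$, the map $A$ is a translation for large $n$.

Thus $\xi|e$ agrees with an affine map on an arithmetic progression that runs along all of $e$ with step $|w|\le qN^{-n}$. Letting $n\to\infty$, we see that $\xi|e$ is affine.

\smallskip\emph{Step 3: $\xi$ is affine.}
Identify a cell $\sigma\subseteq U$ with $M$. Let $\Lambda$ be the map that is affine in each variable separately and agrees with $\xi$ at the vertices of $\sigma$. Put $D=\{0,1/N,1-1/N,1\}$. Each segment across $\sigma$ in a coordinate direction whose other two coordinates lie in $D$ is a long edge of a row of children. So $\xi$ is affine on it. Taking one direction at a time, we find that $\xi=\Lambda$ on $D^3$, and then on all these segments. They contain the vertices of all children. By induction and continuity, $\xi=\Lambda$ on $\sigma$.

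Apply \eqref{eq:rel}, with $A$ a translation, to a row in $\sigma$ in the $l$-th direction. It shows that $\partial_l\Lambda$ is constant on a small cell, and hence on $\R^3$. So $\Lambda$ is affine. The affine maps belonging to two adjacent cells agree on the common face, and by Step~2 also on the edges perpendicular to it. So they are equal. As $U$ is connected, $\xi$ is the restriction of a single affine map $\Lambda$. The same is true for $\xi^{-1}$, and so $\Lambda$ is invertible.

\smallskip\emph{Step 4: $\Lambda$ is a similarity and $N=N'$.}
Each cell has children with faces on the walls of its tunnels. So for each coordinate plane there are a parallel plane $P$ and a point $x\in U\cap P$ such that, near $x$, the sponge $M$ lies on one side of $P$ and meets $P$ in part of a face.

Near $\Lambda(x)$, the sponge $M'$ lies on one side of $\Lambda(P)$. So do the cubes of the small cells that contain $\Lambda(x)$. If $\Lambda(P)$ were not parallel to a coordinate plane, these cubes would meet it only in $\Lambda(x)$ or in edges on a single line. This is impossible, because $M\cap P$ is not contained in a line near $x$. Hence $\Lambda$ permutes the coordinate directions, and near $\Lambda(x)$ the set $M'\cap\Lambda(P)$ is a union of faces.

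The small components of $P\setminus M$ near $x$ are squares with sides $(N-2)N^{-j}$, and all large $j$ occur. The same holds near $\Lambda(x)$ with $N'$ in place of $N$, and $\Lambda$ matches the two families. Since it maps squares to squares in each of the three coordinate planes, $\Lambda$ is a similarity. If $\lambda$ is its ratio, then the sets $\{\lambda(N-2)N^{-j}\}$ and $\{(N'-2)(N')^{-j}\}$ agree near $0$. Hence $N=N'$, and $\lambda$ is a power of $N$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:local} and~\ref{thm:global}]
Theorem~\ref{thm:local} follows from Theorems~\ref{thm:U} and~\ref{thm:reduce}. For $U=U'=M_N$ it shows that $\xi$ is the restriction of a similarity. This similarity preserves the convex hull of $M_N$, which is the unit cube.
\end{proof}

\end{document}
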